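\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathcal K}
\newcommand{\Q}{\mathcal Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\tO}{\widetilde{\mathcal O}}
\newcommand{\na}{\nabla}
\newcommand{\e}{\varepsilon}
\newcommand{\two}{{\rm II}}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\newcommand{\step}[1]{\smallskip\noindent{\bf Step #1.}}

\title[Isometric embeddings below the Janet dimension]{On isometric embeddings with $L^p$ second fundamental form below the Janet dimension}
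\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The isometric immersion problem for an $n$-manifold in $\R^N$ is overdetermined when $N$ is less than the Janet dimension $n(n+1)/2$. A generic metric then has no smooth solution, even locally.

We show that this count does not govern weak solutions of the Gauss--Codazzi--Ricci equations. For each $2\le p<\infty$, every smooth closed Riemannian $n$-manifold has a $W^{2,p}$-isometric embedding into $\R^N$ with $N=\big(\frac{3-\sqrt3}{6}+o(1)\big)n^2\approx0.211\,n^2$. The constant is optimal. To leading order in $n$, the pointwise Gauss equation is therefore the only restriction on the dimension. The proof combines convex integration on thin walls, a Lusin-type construction, and a computation by free probability of the number of normal directions needed to solve the Gauss equation.
\end{abstract}

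\maketitle

\section{Introduction}

\subsection{Submanifold theory}
The second fundamental form and the normal connection $\mathfrak S=(\two,\na^\perp)$ of an isometric immersion $u:(M^n,g)\to\R^N$ satisfy the Gauss--Codazzi--Ricci equations. The fundamental theorem of submanifold theory gives the converse on simply-connected manifolds. See Tenenblat \cite{ten} for smooth solutions, S.~Mardare \cite{mar} and Szopos \cite{sz} for $\mathfrak S\in L^p$ with $p>n$, and Litzinger \cite{lit} for $p=n=2$. Li--Su \cite{ls} treat $L^n$ and larger Morrey spaces in all dimensions. The underlying Pfaff system is solvable even for $L^2$-coefficients, by Auckly--Kapitanski \cite[Lemma~3]{ak}. As the equations are quadratic, $p\ge2$ is the natural range for weak solutions.

All these theorems take the solution $\mathfrak S$ as given. This paper is about the codimensions in which one exists.

\subsection{The Janet dimension}
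The system $u^\#\delta=g$, where $\delta$ is the Euclidean metric, consists of $s_n=n(n+1)/2$ equations for $N$ unknowns. Analytic metrics embed locally in $\R^{s_n}$ by the Janet--Cartan theorem. Smooth closed manifolds embed smoothly in dimension $s_n+O(n)$, by G\"unther's improvement \cite{gu} of Nash's theorem \cite{n2}. For $N<s_n$, a generic smooth metric has no smooth isometric immersion on any open set; see Gromov--Rokhlin \cite{gr}, and Gromov \cite{gro} for the many questions surrounding this count.

In class $C^1$ the count is irrelevant, by Nash \cite{n1} and Kuiper. This flexibility extends to $C^{1,\alpha}$, with an exponent depending on the codimension \cite{kal,cds,chi,in,ll}. Every $\alpha<1$ has recently been reached with $N$ close to $s_n$ \cite{chil,il}. These constructions give no second fundamental form. We are thus led to:

\begin{question}\label{q}
Let $2\le p<\infty$. What is the least $N=N_p(n)$ such that every smooth closed Riemannian $n$-manifold has a $W^{2,p}$-isometric embedding into $\R^N$? Is it smaller than $s_n$?
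\end{question}

We know of no earlier general existence theorem with $N<s_n$, even a local one, in a class where the Gauss--Codazzi--Ricci equations hold.

\subsection{Our main result}
We answer Question~\ref{q} asymptotically.

\begin{theorem}\label{thm:crude}
For every $2\le p<\infty$,
\[
\lim_{n\to\infty}\frac{N_p(n)}{n^2}=\frac{3-\sqrt3}{6}=0.2113\ldots
\]
The same holds when $p=p(n)\ge2$ and $\log p=o(n)$.
\end{theorem}

So fewer than half of the $s_n$ dimensions are needed when $n$ is large. The second assertion covers the range $p\ge n$ of the classical theory.

The constant comes from the Gauss equation $\mathrm{Riem}=\sum_\alpha B_\alpha\wedge B_\alpha$. Here $B_\alpha$ are the components of $\two$, and $\wedge$ is the Kulkarni--Nomizu product. Call a tuple $(B_\alpha)$ of symmetric forms \emph{regular} if every algebraic curvature tensor can be written as $\sum_\alpha B_\alpha\wedge A_\alpha$ with $A_\alpha$ symmetric. Let $\kappa(n)$ be the least length of a regular tuple of the form $(\xi_\alpha\otimes\xi_\alpha)$. The following is our main theorem.

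\begin{theorem}\label{thm:main}
There is an absolute constant $C_0$ with the following property. Let $(M^n,g)$ be a smooth closed Riemannian manifold, $n\ge2$, and let
\[
2\le p<\infty,\qquad N\ge\kappa(n)+C_0\,n\log p .
\]
Then every smooth strictly short map $M\to\R^N$ is a uniform limit of isometric embeddings of class $C^1\cap W^{2,p}$.
\end{theorem}

\begin{theorem}\label{thm:gauss}
We have $\kappa(n)\le\big(\frac{3-\sqrt3}{6}+o(1)\big)n^2$ as $n\to\infty$.
\end{theorem}

The bound known to us for solving the Gauss equation, due to Berger--Bryant--Griffiths \cite{bbg}, is of order $n^2/2$. The lower bound in Theorem~\ref{thm:crude} is a dimension count, and holds already for local $W^{2,2}$-immersions (Proposition~\ref{prop:lower}).

\subsection{Outline of the proof}
Consider a metric defect of size $\e$ varying on the unit scale. Suppose that it is replaced by a new defect oscillating at frequency $\sigma$. To control second derivatives we need the new defect to be much smaller than $\e\sigma^{-2}$; that is, its curvature must decrease.

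We achieve $\e\sigma^{-3}$. About $\kappa(n)$ normal directions carry a regular tuple and absorb the curvature of the defect. The rest of the defect is moved onto thin walls, and there it is absorbed by Nash spirals. There are many families of walls, but only $O(n)$ meet at any point, so the spirals need only $O(n)$ further directions. After $O(\log p)$ such corrections the defect is small enough to be removed entirely outside an open set of very small measure. We then start again inside that set. Second derivatives grow each time, but the measure decreases faster than their $p$-th power grows.

\subsection{Organisation and remarks}
Notation is fixed in \S\ref{sec:prelim}. The Gauss equation is studied in \S\ref{sec:gauss}, where Theorem~\ref{thm:gauss} is proved. The key correction lemma is in \S\ref{sec:key}, and Theorem~\ref{thm:main} is proved in \S\ref{sec:proof}. The lower bound and the consequence for the Gauss--Codazzi--Ricci equations are in \S\ref{sec:weak}.

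Several devices are borrowed. The spirals and the decomposition into primitive metrics are Nash's \cite{n1}. Integration by parts on the defect is used in \cite{chi}, and short maps with a variable scale in \cite{cs}. Concentrating the bending on walls is in the spirit of piecewise linear isometries \cite{zal}, and shifted grids are classical in dimension theory \cite{os}. The Cantor construction is modelled on Alberti's Lusin theorem \cite{alb}. The freeness of random matrices acting on overlapping tensor factors was studied by Charlesworth--Collins \cite{cc}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Geometry}
We write $\xi^2=\xi\otimes\xi$ and $\xi\odot\eta=\sym(\xi\otimes\eta)$. The Levi-Civita connection of $g$ is $\na$, and $D$ denotes derivatives in a chart.

Let $E$ be a vector space of dimension $n$. For $A,B\in S^2E$ put
\[
(A\wedge B)_{ijkl}=\tfrac12\big(A_{ik}B_{jl}+A_{jl}B_{ik}-A_{il}B_{jk}-A_{jk}B_{il}\big).
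\]
This product maps $S^2(S^2E)$ onto the space $\K$ of algebraic curvature tensors. Its kernel is the copy of $S^4E$ spanned by the elements $\xi^2\cdot\xi^2$. In particular
\begin{equation}\label{dimK}
\dim\K=\binom{s_n+1}{2}-\binom{n+3}{4}.
\end{equation}
For a field $H$ of symmetric matrices on $\R^n$ let
\[
\mathcal R(H)_{ijkl}=\tfrac12\big(\partial_{jk}H_{il}+\partial_{il}H_{jk}-\partial_{ik}H_{jl}-\partial_{jl}H_{ik}\big)\in\K .
\]
For $u\in W^{2,2}$ we have, in distributions,
\begin{equation}\label{gaussid}
\mathcal R(Du^\top Du)=\sum_a D^2u^a\wedge D^2u^a .
\end{equation}
By Saint-Venant's theorem, a homogeneous polynomial $H$ of degree $j$ with $\mathcal R(H)=0$ equals $\sym Dw$ for a homogeneous polynomial $w$ of degree $j+1$.

\subsection{Functions with a variable scale}\label{sec:scale}
Let $\rho:M\to[0,1]$ be $1$-Lipschitz and $U=\{\rho>0\}$. Let $\lambda\ge1$, and let $W$ be a constant multiple of a power of $\rho$. For a smooth tensor $f$ on $U$ we write
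\[
f=\cO_\lambda(W)\quad\text{if}\quad|\na^jf|\le C_j\,W\,(\lambda/\rho)^j\quad(j=0,1,2,\ldots).
\]
Only finitely many $j$ are ever used, their number depending on $n$ and $p$.

A large parameter $\mu$ will be fixed near the end. Constants in $\cO_\lambda$, $\lesssim$ and $\approx$ may depend on $(M,g)$, $p$ and the choices in \S\ref{sec:data}. They do not depend on $\mu$, on $\rho$, or on the map being corrected. We write $\tO(W)$ for $\cO_1(W)$ with constants that may also depend on $\mu$. For symmetric $2$-tensors,
\[
H\equiv H'\quad\text{means}\quad H-H'=\sym\na w+\tO(\rho^3)\ \text{ for some $1$-form }w=\tO(\rho^3).
\]
Whitney's construction gives a smooth $\hat\rho=\cO_1(\rho)$ with $\frac12\rho^2\le\hat\rho^2\le2\rho^2$. It also gives smooth functions $\chi_l=\cO_1(1)$, indexed by \emph{levels} $l\in\Z$, with
\[
\sum_l\chi_l^4=1\ \text{ on }U,\qquad\supp\chi_l\subset\{2^{-l-1}<\rho<2^{-l+1}\}.
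\]
At most two levels occur at any point.

\section{The Gauss equation}\label{sec:gauss}

\subsection{The size of $\kappa(n)$}
The dual $\K^*$ consists of the symmetric bilinear forms $F$ on $S^2E$ with $F(\xi^2,\xi^2)=0$ for all $\xi$. Given $\xi_1,\ldots,\xi_k\in E$, let $I\subset S^2E^*$ be the space of quadrics vanishing at these points. The annihilator of $\sum_\alpha\xi_\alpha^2\wedge S^2E$ is
\begin{equation}\label{Y}
Y=\{F\in\K^*:F(\xi_\alpha^2,\cdot)=0\ \forall\alpha\}=\ker\big(S^2I\to S^4E^*\big).
\end{equation}
The tuple $(\xi_\alpha^2)$ is regular exactly when $Y=0$. This condition is Zariski open, so we may work over $\C$ when estimating $\kappa(n)$.

\begin{lemma}\label{lem:clean}
Let $Y\subset\K^*$ have dimension $y$. There are $\lceil2\sqrt y\rceil$ vectors $\xi$ such that no nonzero $F\in Y$ satisfies $F(\xi^2,\cdot)=0$ for all of them.
\end{lemma}

\begin{proof}
Identify $F$ with the polynomial $F(x^2,z^2)$, which is symmetric under $x\leftrightarrow z$. Give the $2n$ variables rationally independent weights. Choose a basis of $Y$ whose monomials of highest weight $x^{a_i}z^{b_i}$ are distinct. Either the $a_i$ or the $b_i$ take $r\ge\sqrt y$ distinct values. By symmetry we may assume that $b_1,\ldots,b_r$ are distinct.

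Let $c_{ij}(x)$ be the coefficient of $z^{b_j}$ in the $i$-th basis element, for $i,j\le r$. The monomial $x^{a_1+\cdots+a_r}$ occurs in the diagonal term of $\det(c_{ij})$, and every other term has smaller weight. So the determinant is not zero. Hence $F\mapsto F(\xi^2,\cdot)$ has rank at least $\sqrt y$ on $Y$ for generic $\xi$. Passing to its kernel lowers $\sqrt y$ by at least $\frac12$. Now repeat.
\end{proof}

\begin{lemma}\label{lem:free}
Let $c=1-1/\sqrt3$ and $q=\lceil cd^2\rceil$. For each pair $e\subset\{1,2,3,4\}$, let $I_e\subset\C^d\otimes\C^d$ be the annihilator of $q$ generic decomposable tensors, placed in the two factors of $(\C^d)^{\otimes4}$ named by $e$. Then the kernel of the sum map
\[
(I_{12}\otimes I_{34})\oplus(I_{13}\otimes I_{24})\oplus(I_{14}\otimes I_{23})\longrightarrow(\C^d)^{\otimes4}
\]
has dimension $o(d^4)$ as $d\to\infty$.
\end{lemma}

\begin{proof}
The domain has dimension $(1+o(1))d^4$, so we must show that the rank is $(1-o(1))d^4$. Take independent complex Gaussian vectors $x_{e,j},z_{e,j}$ with covariance $d^{-1}\mathrm{Id}$. Let
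\[
W_e=\sum_{j\le q}x_{e,j}x_{e,j}^*\otimes z_{e,j}z_{e,j}^*
\]
act in the factors named by $e$, and let $P_e$ be the projection onto its kernel. We may take $P_eP_{e^c}$ to be the projection onto $I_e\otimes I_{e^c}$. Write $\tr$ for the normalised trace.

Expand $\mathbb E\tr(W_{e_1}\cdots W_{e_\ell})$. Group the terms according to the partition $\pi$ of $\{1,\ldots,\ell\}$ that records which labels $(e_t,j_t)$ coincide. Each $\pi$ occurs $(c+o(1))^{|\pi|}d^{2|\pi|}$ times. For $a\in\{1,2,3,4\}$ let $J_a=\{t:a\in e_t\}$, with cyclic permutation $\gamma_a$, and let $\pi_a$ be the restriction of $\pi$ to $J_a$. By Wick's formula, a factor $a$ with $J_a\ne\emptyset$ contributes
\[
\sum_\tau d^{\,\#(\tau^{-1}\gamma_a)-|J_a|-1}.
\]
Here $\tau$ runs over the permutations of $J_a$ preserving each block of $\pi_a$, and $\#$ counts cycles. Recall that $\#\tau+\#(\tau^{-1}\gamma_a)\le|J_a|+1$, with equality exactly when the cycles of $\tau$ are increasing and noncrossing \cite{ns}. So the contribution is $d^{-|\pi_a|}(1+o(1))$ if $\pi_a$ is noncrossing, and $o(d^{-|\pi_a|})$ otherwise. Since $\sum_a|\pi_a|=2|\pi|$,
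\[
\lim_{d\to\infty}\mathbb E\tr(W_{e_1}\cdots W_{e_\ell})=\sum_\pi c^{|\pi|}.
\]
The sum is over partitions whose blocks have constant label $e$, and in which blocks labelled $e,e'$ may cross only if $e'=e^c$.

Group the blocks of $\pi$ into the connected components of the crossing relation. The last formula becomes the free moment--cumulant formula, with cumulants that vanish unless all labels lie in one set $\{e,e^c\}$. By Speicher's criterion \cite{ns}, the three pairs $(W_e,W_{e^c})$ are free in the limit. Each $W_e$ has the Marchenko--Pastur limit law of rate $c$, which is compactly supported and has an isolated atom of mass $1-c$ at $0$.

Take a continuous $0\le\phi\le1$ with $\phi(0)=1$ that vanishes on the rest of the support. Then $\phi(W_e)\ge P_e$, and both expected traces tend to $1-c$. So $\phi(W_e)-P_e\to0$ in mean square. It follows that the three projections $P_eP_{e^c}$ converge in joint distribution to free projections of trace $(1-c)^2=\frac13$.

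For free projections $p,p'$, the trace of $p\vee p'$ is the minimum of $1$ and the sum of their traces \cite{vdn}. Hence the limit law of the sum of our three projections has no atom at $0$. By weak convergence, the expected dimension of the kernel of this sum is $o(d^4)$. The generic rank is at least the expected rank, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gauss}]
Linear surjections of $E$ preserve regularity, so $\kappa$ is nondecreasing. It thus suffices to take $n=rd$, with $r$ fixed and $d\to\infty$. Split $E=E_1\oplus\cdots\oplus E_r$ with $\dim E_a=d$. Choose $s_d$ generic points in each $E_a$, and $q$ generic points in each $E_a\oplus E_b$. Then $I=\bigoplus_{a<b}I_{ab}$, where $I_{ab}\subset E_a^*\otimes E_b^*$ is as in Lemma~\ref{lem:free}.

The map in \eqref{Y} preserves the multidegree with respect to the splitting. In a multidegree involving four distinct summands its kernel has dimension $o(d^4)$, by Lemma~\ref{lem:free}. The other multidegrees have total dimension at most $Cr^3d^4$. Thus $\dim Y\le(C/r+o(1))n^4$, with $C$ absolute. By Lemma~\ref{lem:clean},
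\[
\kappa(n)\le\binom r2q+rs_d+2\sqrt{\dim Y}+1\le\Big(\frac c2+\frac{C'}{\sqrt r}+o(1)\Big)n^2 .
\]
Let $r\to\infty$, and note that $c/2=(3-\sqrt3)/6$.
\end{proof}

\subsection{An algebraic decomposition}
Regularity will enter through the next lemma.

\begin{lemma}\label{lem:alg}
Let $(B_\alpha)$ be regular, and let $\omega_i\in E$ be finitely many vectors whose fourth powers span $S^4E$. Every family $C_i\in S^2E$ can be written as
\[
C_i=\sum_jc_{ij}\,\omega_j^2+\sum_\alpha a_{\alpha i}B_\alpha,\qquad\text{with }c_{ij}=-c_{ji}\text{ for }i\ne j .
\]
\end{lemma}

\begin{proof}
The $\omega_i^2$ span $S^2E$. By regularity we may choose $a_{\alpha i}$ with
\[
\sum_\alpha B_\alpha\wedge\sum_ia_{\alpha i}\omega_i^2=\sum_iC_i\wedge\omega_i^2 .
\]
After subtraction we may therefore assume $\sum_iC_i\wedge\omega_i^2=0$. Write $C_i=\sum_jc_{ij}\omega_j^2$ in any way. Then $\sum c_{ij}\,\omega_i^2\cdot\omega_j^2\in S^2(S^2E)$ is a combination of the elements $\omega_i^2\cdot\omega_i^2$. Subtracting a diagonal and an antisymmetric matrix, we may assume that this sum vanishes and that $c$ is symmetric.

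Now $c$ is a sum of matrices $r_it_j+t_ir_j$, where $\sum_jr_j\omega_j^2=0$. Replacing each of them by the antisymmetric matrix $r_it_j-t_ir_j$ does not change the $C_i$.
\end{proof}

\section{Correcting the metric on thin walls}\label{sec:key}

\subsection{Walls}

\begin{lemma}\label{lem:walls}
Let $\eta_1,\ldots,\eta_I\in\Z^m\setminus\{0\}$. There are numbers $t_i$, a smooth $1$-periodic function $\Theta=\vartheta^2$ of mean one with $\vartheta$ smooth, and families $\mathcal F_i$ of smooth functions $\beta\ge0$ on $\R^m$, with the following properties. Each $\mathcal F_i$ consists of the $\Z^m$-translates of finitely many functions with supports of diameter at most $1$, and:
\begin{enumerate}
\item at each $y\in\R^m$, at most $m$ of the numbers $\Theta(\eta_i\cdot y-t_i)$ are nonzero;
\item $\sum_{\beta\in\mathcal F_i}\beta\ge1$ on the support of $y\mapsto\Theta(\eta_i\cdot y-t_i)$;
\item the support of each $\beta\in\mathcal F_i$ meets the supports of at most $m$ members of $\mathcal F_1\cup\cdots\cup\mathcal F_{i-1}$.
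\end{enumerate}
\end{lemma}

\begin{proof}
A \emph{wall} in $\R^m/\Z^m$ is a set $\{\eta\cdot y=t\bmod1\}$ with $\eta\in\Z^m\setminus\{0\}$. We choose all offsets $t$ below so that, together with $1$, they are rationally independent. Any $m+1$ integer vectors satisfy an integer relation, so no $m+1$ of our walls have a common point.

Let $H_i$ be the wall with data $(\eta_i,t_i)$. We cut $H_1,H_2,\ldots$ in turn into finitely many small compact pieces. A single cut divides one piece into two along one new coordinate wall, or along two parallel ones if a whole circle is being cut. No wall is used for more than one cut. A cut raises the number of pieces containing $y$ by at most one, and only if $y$ lies on a new wall. So every point lies in at most $m$ pieces.

Cut $H_i$ into pieces of diameter less than $\frac1{10}$, so small that all the earlier pieces meeting any one of them have a common point. This is possible by compactness. Each piece then meets at most $m$ pieces of $H_1,\ldots,H_{i-1}$. Lift the pieces to $\R^m$. For each one choose $\beta$ equal to $1$ near it, and supported so close to it that no new intersections arise. Finally, take $\vartheta$ supported sufficiently close to $\Z$.
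\end{proof}

\subsection{The fixed data}\label{sec:data}
Fix a smooth embedding $X:M\to\R^m$ with $m=2n$. For $\eta\in\Z^m$ we use the phase function $\eta\cdot X$ on $M$.

\smallskip\noindent\emph{The Gauss phases.}
Call a tuple of covectors $\xi_\alpha$ \emph{good} if it spans and $(\xi_\alpha^2)$ is regular. Let $Z_j\subset(\C^n)^j$ be the algebraic set of $j$-tuples that are not good. It is a proper subset for $j\ge\kappa(n)+n$. From then on $\operatorname{codim}Z_{j+1}>\operatorname{codim}Z_j$. Indeed, $Z_{j+1}$ lies in each of the $j+1$ cylinders over $Z_j$. A component of codimension $\operatorname{codim}Z_j$ would be a component of every cylinder, hence invariant under translation in every variable, which is absurd. So $Z_{\kappa(n)+2n}$ has codimension greater than $n$.

Put $k=\kappa(n)+2n+2m$. By a dimension count, almost every choice of $\zeta_1,\ldots,\zeta_k\in\R^m$ has this property: at each point of $M$, any $k-2m$ of the covectors $\xi_\alpha=d(\zeta_\alpha\cdot X)$ form a good tuple. The property is open and unchanged by scaling, so we may take $\zeta_\alpha\in\Z^m\setminus\{0\}$.

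Apply Lemma~\ref{lem:walls} to the $\zeta_\alpha$, obtaining $t^0_\alpha$ and $\Theta^0$. Let $\mathcal B$ be the compact set of $b\in\R^k$ such that $|b_\alpha|\le1+\max\Theta^0$ for all $\alpha$, and $b_\alpha=1$ for all but at most $2m$ indices. For $b\in\mathcal B$ the tuple $(b_\alpha\xi_\alpha^2)$ is regular at every point. Fix $K\geq 4$ with
\begin{equation}\label{K}
\frac4K\,g\le\sum_{\alpha\le k}b_\alpha^2\xi_\alpha^2\le\frac K4\,g\qquad(b\in\mathcal B).
\end{equation}

\noindent\emph{The wall phases.}
Choose finitely many $\psi_i=\eta_i\cdot X$, with $\eta_i\in\Z^m\setminus\{0\}$ and $\omega_i=d\psi_i$, as follows. The $\omega_i^4$ span $S^4T^*_xM$ for all $x$. Moreover, every form $H$ with $(8K)^{-1}g\le H\le8Kg$ is interior to the cone generated by the $\omega_i^2$. Both can be arranged by compactness. A partition of unity then gives smooth positive functions $\mathsf f_i$ on this compact set of forms with
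\begin{equation}\label{dec}
H=\sum_i\mathsf f_i(H)\,\omega_i^2 .
\end{equation}
Apply Lemma~\ref{lem:walls} to the $\eta_i$, obtaining $t_i$, $\Theta=\vartheta^2$ and $\mathcal F_i$. Let $P$ and $P^0$ be the periodic functions of mean zero with $P''=1-\Theta$ and $(P^0)''=1-\Theta^0$.

\smallskip\noindent\emph{The number of normal fields.}
Let $R$ be the least integer with $(17/16)^{R-1}\ge404p$, and put
\begin{equation}\label{count}
k_*=k+6(R+1)(2m+1).
\end{equation}
Then $k_*+2n\le\kappa(n)+C_0n\log p$ for an absolute constant $C_0$.

In \S\ref{sec:proof} we replace $(g,X)$ by $(L^2g,LX)$ with $L\ge1$. This preserves the properties above and only improves derivative bounds. All constants will be uniform in $L$.

\subsection{Key Lemma}
Let $\rho$ and $U$ be as in \S\ref{sec:scale}. Let $u:U\to\R^N$ be a smooth immersion with orthonormal normal fields $\nu_1,\ldots,\nu_{k_*}$. Put $h=g-u^\#\delta$ and $B_\alpha=\langle\na^2u,\nu_\alpha\rangle$. To leading order, adding $\sum v_\alpha\nu_\alpha$ to $u$ changes the metric by
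\[
\Q(v)=\sum_\alpha\big(dv_\alpha^2-2v_\alpha B_\alpha\big).
\]
Since $dv\odot d\dot v=\sym\na(\dot v\,dv)-\dot v\,\na^2v$, for $v,\dot v=\tO(\rho^2)$ we have
\begin{equation}\label{incr}
\Q(v+\dot v)\equiv\Q(v)+\sum_\alpha\big(d\dot v_\alpha^2-2\dot v_\alpha(B_\alpha+\na^2v_\alpha)\big).
\end{equation}

\begin{lemma}\label{lem:key}
Assume that $\sup\rho$ is small, and that
\begin{equation}\label{hyp}
\na^2u=\cO_1(1),\quad\na\nu_\alpha=\cO_1(1),\quad h=\cO_1(\rho^2),\quad(2K)^{-1}\rho^2g\le h\le2K\rho^2g .
\end{equation}
There is a constant $\gamma>0$ such that for all large $\mu$ the following holds. There are $\lambda=\lambda(\mu)\ge\mu^3$, a map $v=\tO(\rho^2)$, and a map $b:U\to\mathcal B$ with $b=\cO_\mu(1)$, such that
\begin{gather}
h\equiv\Q(v)+\cO_\lambda\big(\mu^{-100p}(\rho/\lambda)^2\big),\qquad\na^2v=\cO_\lambda(\mu^3),\label{key1}\\
B_\alpha+\na^2v_\alpha=\gamma\mu\,b_\alpha\xi_\alpha^2+\cO_\lambda(\mu^{1/2})\qquad(\alpha\le k).\label{key2}
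\end{gather}
\end{lemma}

\begin{proof}
The proof has five steps.

\step1 We first flatten most of the components $\alpha>k$ near each point.

Put $J=2m+1$. Divide the indices $\alpha>k$ into \emph{pools} labelled by $\{0,\ldots,R\}\times\Z/3$. Each pool consists of $J$ pairs of indices, called \emph{colours}. Level $l$ uses the pools $(j,l\bmod3)$.

Let $\theta>0$ be small. For the $c$-th colour of a pool used by level $l$, consider the grid $\theta2^{-l}\big(\Z^m+\frac cJ(1,\ldots,1)\big)$. Keep those of its cubes $Q$ whose preimage under $X$ meets $\supp\chi_l$, and pick $y_Q\in X^{-1}(Q)$. The \emph{core} of $Q$ is the set of its points at distance at least $\theta2^{-l}/(4J)$ from $\partial Q$. Let $\varphi_Q$ be a standard cut-off supported inside $Q$ and equal to $1$ near the core. For both indices $\alpha$ of the colour put
\[
v^0_\alpha=-\sum_Q\varphi_Q(X)\,\big\langle u-u(y_Q),\nu_\alpha(y_Q)\big\rangle ,
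\]
summing over all levels that use the pool. For small $\theta$ the summands have disjoint supports in $U$.

We have $|v^0|\lesssim\theta^2\rho^2$ and $|dv^0|\lesssim\theta\rho$, uniformly in $\theta$. Fix $\theta$ so that $|\Q(v^0)|\le\rho^2/(100K)$. Then $v^0=\cO_1(\rho^2)$, and over each core
\begin{equation}\label{flat}
B_\alpha+\na^2v^0_\alpha=\big\langle\na^2u,\nu_\alpha-\nu_\alpha(y_Q)\big\rangle=\cO_1(\rho).
\end{equation}
Consider a set in $\R^m$ of diameter at most $\theta2^{-l}/(10J)$ that meets $X(\supp\chi_l)$. It lies in a core for at least $m+1$ colours of each pool used by level $l$. Indeed, each of the $m$ coordinates excludes at most one colour.

\step2 We next absorb tensors supported on walls.

For $\Lambda\ge\mu$ write
\[
\Theta_{il}=\Theta(2^l\Lambda\psi_i-t_i),\qquad P_{il}=(2^l\Lambda)^{-2}P(2^l\Lambda\psi_i-t_i).
\]
Below, $\Lambda$, $\sigma\ge1$ and $\delta\le1$ are powers of $\mu$. Let $A_{il}=\cO_\Lambda(\delta^{1/2}\rho)$ be supported in $\supp\chi_l$, and fix $j\in\{0,\ldots,R\}$. We claim that there is $z=\tO(\rho^2)$, with components only in the pools $(j,\cdot)$, such that
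\begin{equation}\label{spiral}
\begin{gathered}
\Q(v^0+z)-\Q(v^0)\equiv\sum_{i,l}A_{il}^2\,\Theta_{il}\,\omega_i^2+\cO_\Lambda(\delta\rho^2\sigma^{-4}),\\
\na^2z=\cO_{\Lambda\sigma^2}(\delta^{1/2}\Lambda\sigma^2).
\end{gathered}
\end{equation}

Fix $l$. Pull back the families $\mathcal F_i$ by $2^l\Lambda X$, and keep the members whose supports meet $\supp\chi_l$. For large $\mu$, each support lies over a core for at least $m+1$ colours of the pool $(j,l\bmod3)$. We assign one of these colours to each member, in order of increasing $i$. By Lemma~\ref{lem:walls}(3), we can do so in such a way that members with the same colour and different $i$ have disjoint supports.

Let $\beta_{ic}$ be the sum of the members of $\mathcal F_i$ of colour $c$, and put
\[
A_{ilc}=A_{il}\,\vartheta(2^l\Lambda\psi_i-t_i)\,\beta_{ic}\Big(\sum_{c'}\beta_{ic'}^2\Big)^{-1/2}.
\]
By Lemma~\ref{lem:walls}(2), $A_{ilc}=\cO_\Lambda(\delta^{1/2}\rho)$ and $\sum_cA_{ilc}^2=A_{il}^2\Theta_{il}$. Regard the two components of a colour as one complex function, and set
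\[
z_c=\sum_{i,l}(2^l\Lambda\sigma^2)^{-1}A_{ilc}\exp\big(\sqrt{-1}\,2^l\Lambda\sigma^2\psi_i\big),
\]
where $l$ runs over the levels using that pool. The summands have disjoint supports. Hence, exactly,
\[
dz_c\odot d\bar z_c=\sum_{i,l}\big(A_{ilc}^2\,\omega_i^2+(2^l\Lambda\sigma^2)^{-2}\,dA_{ilc}^2\big),
\]
where $dA^2$ means $(dA)^2$. The remaining term in \eqref{incr} is $\tO(\rho^3)$, by \eqref{flat}. This proves \eqref{spiral}. Note that the frequency $\Lambda\sigma^2$ of the spirals enters the error only through terms $\tO(\rho^3)$.

\step3 We record three ways of integrating by parts.

For any two functions, $f\na^2f'-f'\na^2f=\sym\na(f\,df'-f'df)$. On $\supp\chi_l$ we have $\na^2P_{il}=(1-\Theta_{il})\omega_i^2+\tO(\rho)$. Let $f=\tO(\rho^2)$ and $c=\tO(1)$ be supported in $\supp\chi_l$. Dropping the index $l$, we obtain
\begin{align}
f\omega_i^2&\equiv f\,\Theta_i\,\omega_i^2+P_i\na^2f,\label{ibp1}\\
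c\,(P_i\omega_j^2-P_j\omega_i^2)&\equiv c\,(P_i\Theta_j\omega_j^2-P_j\Theta_i\omega_i^2)-dc\odot(P_i\,dP_j-P_j\,dP_i).\label{ibp2}
\end{align}
If $G$ is periodic with a periodic primitive $G_1$, and $\psi$ is one of our phases, then also
\begin{equation}\label{ibp3}
f\,G(2^l\Lambda\psi)\,d\psi^2\equiv-(2^l\Lambda)^{-1}G_1(2^l\Lambda\psi)\,df\odot d\psi .
\end{equation}

\step4 We install a regular tuple and make a first correction.

For $\alpha\le k$ put
\begin{gather*}
v_\alpha=\gamma\mu\sum_l\chi_l^4\,(2^l\mu)^{-2}P^0(2^l\mu\,\zeta_\alpha\cdot X-t^0_\alpha),\\
b_\alpha=1-\sum_l\chi_l^4\,\Theta^0(2^l\mu\,\zeta_\alpha\cdot X-t_\alpha^0).
\end{gather*}
Then $b\in\mathcal B$ by Lemma~\ref{lem:walls}(1). Also $v_\alpha=\cO_\mu(\rho^2/\mu)$ and $\na^2v_\alpha=\gamma\mu b_\alpha\xi_\alpha^2+\cO_\mu(1)$.

Up to $\cO_\mu(\rho^2/\mu)$, the tensor $dv_\alpha^2$ is a locally finite sum of terms $f\,G(2^l\mu\,\zeta_\alpha\cdot X)\,\xi_\alpha^2$. Here $f=\cO_1(\gamma^2\rho^2)$, and $G$ belongs to a finite list of periodic functions. Apply \eqref{ibp3} to $G$ minus its mean. We find that these components contribute to $\Q$ an amount $\equiv\bar h+\cO_\mu(\rho^2/\mu)$, where $\bar h=\cO_1(\gamma^2\rho^2)$. Fix $\gamma$ so that $|\bar h|\le\rho^2/(100K)$.

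Let $\delta_1=\mu^{-1/2}$. By \eqref{dec},
\[
h-\Q(v^0)-\bar h-\delta_1\hat\rho^2g=\sum_if_i\,\omega_i^2,\qquad f_i=\cO_1(\rho^2),\quad f_i\gtrsim\rho^2 .
\]
Apply \eqref{ibp1} to $\chi_l^4f_i$ with $\Lambda=\mu$; its last term is $\cO_\mu(\rho^2/\mu^2)$. Then apply \eqref{spiral} in the pools $(0,\cdot)$, with $A_{il}=\chi_l^2\sqrt{f_i}$, $\delta=1$ and $\Lambda=\sigma=\mu$. These spirals have Hessian $\cO_{\mu^3}(\mu^3)$.

Let $v$ denote the sum of all perturbations made so far, and let $\lambda_1=\mu$. We have obtained the case $j=1$ of
\begin{equation}\label{ind}
\begin{gathered}
h\equiv\Q(v)+H_j,\qquad H_j=\delta_j\hat\rho^2g+\cO_{\lambda_j}(\mu^{-1/32}\delta_j\rho^2),\\
\widetilde B_\alpha:=B_\alpha+\na^2v_\alpha=\gamma\mu b_\alpha\xi_\alpha^2+\cO_{\lambda_j}(\mu^{1/2})\qquad(\alpha\le k).
\end{gathered}
\end{equation}

\step5 We improve \eqref{ind} for $j=1,\ldots,R$.

Define
\[
\e_j=\frac{\delta_j\lambda_j^2}{\mu^2},\qquad\sigma_j=\e_j^{-1/8},\qquad\lambda_{j+1}=\sigma_j\lambda_j,\qquad\delta_{j+1}=\sigma_j^{-5/2}\delta_j .
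\]
Then $\e_1=\mu^{-1/2}$ and $\e_{j+1}=\e_j^{17/16}$. Assume \eqref{ind} for $j$, and take $\Lambda=\lambda_{j+1}$. By \eqref{dec},
\[
H_j-\delta_{j+1}\hat\rho^2g=\sum_if_i\,\omega_i^2,\qquad f_i=\cO_{\lambda_j}(\delta_j\rho^2),\quad f_i\gtrsim\delta_j\rho^2 .
\]
Write $\na^2(\chi_l^4f_i)=\chi_l^2C_{il}$, where $C_{il}=\cO_{\lambda_j}(\e_j\mu^2)$ is supported in $\supp\chi_l$.

For large $\mu$, the tuple $(\widetilde B_\alpha/\mu)_{\alpha\le k}$ stays in a fixed compact set of regular tuples. The linear surjection in Lemma~\ref{lem:alg} has a smooth right inverse there, for instance the Moore--Penrose inverse. So, for each $l$,
\[
C_{il}=\sum_{i'}c_{ii'l}\,\omega_{i'}^2+\sum_{\alpha\le k}a_{\alpha il}\widetilde B_\alpha,\qquad c=\cO_{\lambda_j}(\e_j\mu^2),\quad a=\cO_{\lambda_j}(\e_j\mu).
\]
Here $c$ and $a$ are supported in $\supp\chi_l$, and $c$ is antisymmetric in $(i,i')$ off the diagonal.

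Apply \eqref{ibp1} to $\chi_l^4f_i$ and insert this decomposition. Treat the off-diagonal terms by \eqref{ibp2}, and the diagonal terms by \eqref{ibp3} with $G$ a translate of $P$. In both cases the error contains one derivative of $\chi_l^2c$, and has size $\e_j\mu^2(\lambda_j/\rho)(\rho/\Lambda)^3=\delta_j\rho^2\sigma_j^{-3}$. Therefore
\begin{equation}\label{main}
\sum_if_i\,\omega_i^2\equiv\sum_{i,l}\big(\chi_l^4f_i+\chi_l^2F_{il}\big)\Theta_{il}\,\omega_i^2-2\sum_{\alpha\le k}\dot v_\alpha\widetilde B_\alpha+\cO_\Lambda(\delta_j\rho^2\sigma_j^{-3}),
\end{equation}
where
\begin{align*}
F_{il}&=\sum_{i'\ne i}c_{i'il}P_{i'l}=\cO_\Lambda(\delta_j\rho^2\sigma_j^{-2}),\\
\dot v_\alpha&=-\tfrac12\sum_{i,l}\chi_l^2\,a_{\alpha il}P_{il}=\cO_\Lambda\big(\e_j\mu\,\rho^2/\Lambda^2\big).
\end{align*}

Add $\dot v_\alpha$ to $v_\alpha$ for $\alpha\le k$. By \eqref{incr}, this accounts for the middle term of \eqref{main}, up to $d\dot v_\alpha^2=\cO_\Lambda(\e_j\delta_j\rho^2\sigma_j^{-2})$. It changes $\widetilde B_\alpha$ by $\cO_\Lambda(\e_j\mu)$.

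For the first term of \eqref{main}, use \eqref{spiral} in the pools $(j,\cdot)$, which have not been touched since Step~1. Take $\delta=\delta_j$, $\sigma=\sigma_j$ and
\[
A_{il}=\chi_l^2\sqrt{f_i}+\frac{F_{il}}{2\sqrt{f_i}},\qquad\text{so that}\quad A_{il}^2=\chi_l^4f_i+\chi_l^2F_{il}+\cO_\Lambda(\delta_j\rho^2\sigma_j^{-4}).
\]
These spirals have Hessian of size $\delta_j^{1/2}\lambda_j\sigma_j^3=\mu\e_j^{1/8}\le\mu$. All the errors are $\cO_\Lambda(\delta_j\rho^2\sigma_j^{-3})=\cO_\Lambda(\sigma_j^{-1/2}\delta_{j+1}\rho^2)$, and $\sigma_j^{-1/2}\le\mu^{-1/32}$. This proves \eqref{ind} for $j+1$.

Finally, let $\lambda=\lambda_{R+1}\sigma_R^2$. The choice of $R$ gives $\e_R\le\mu^{-202p}$. So $\lambda\ge\mu^3$, and $\lambda$ dominates all the frequencies used. Moreover
\[
\delta_{R+1}\lambda^2=\mu^2\e_{R+1}\sigma_R^4\le\mu^2\e_R^{1/2}\le\mu^{-100p}.
\]
Thus \eqref{ind} for $j=R+1$ yields \eqref{key1} and \eqref{key2}.
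\end{proof}

\section{Proof of the Main Theorem}\label{sec:proof}

Let $N\ge k_*+2n$; see \eqref{count}. Given a small $\rho_0>0$, we call a triple $(u,\rho,L)$ \emph{admissible} if:
\begin{itemize}
\item $\rho:M\to[0,\rho_0]$ is $L$-Lipschitz;
\item $u\in C^{1,1}(M,\R^N)$ is smooth on $U=\{\rho>0\}$;
\item the defect $h=g-u^\#\delta$ satisfies
\end{itemize}
\[
K^{-1}\rho^2g\le h\le K\rho^2g\ \text{ on }M,\qquad|\na^2u|\le L\ \text{ and }\ |\na^2h|\le L^2\ \text{ on }U .
\]
In particular $u$ is isometric outside $U$.

We start from a smooth embedding $u_0$. Its normal bundle has rank $N-n$ over an $n$-manifold, so it has $N-2n\ge k_*$ orthonormal sections $\nu^0_\alpha$. Every map below has differential within $\frac15$ of $du_0$. Its normal fields $\nu_\alpha$ are obtained by projecting the $\nu_\alpha^0$ to its normal space and orthonormalising.

\begin{proposition}\label{prop:iter}
There are $\mu$ and $C_*$, depending only on $(M,g)$, $N$ and $p$, such that the following holds for all small $\rho_0$. Let $u_0$ be a smooth embedding with $|g-u_0^\#\delta|\le K\sqrt n\rho_0^2$, and let $L_0$ be large depending on $u_0$. Let $(u,\rho,L)$ be admissible, with $L\ge L_0$ and $|du-du_0|\le\frac1{10}$. Then there is an admissible $(u',\rho',\mu^4L)$ with
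\begin{gather*}
\rho'\le\rho/2,\qquad\vol\{\rho'>0\}\le\tfrac12\mu^{-4p}\vol U,\\
|u'-u|\le C_*\rho^2/L,\qquad|du'-du|\le C_*\rho,\qquad|\na^2u'|\le\mu^4L\ \text{ a.e.\ on }U .
\end{gather*}
\end{proposition}

\begin{proof}
Replacing $(g,X,u)$ by $(L^2g,LX,Lu)$, we may assume $L=1$. We take $L_0$ so large that, after this rescaling, the finitely many derivatives of the $\nu^0_\alpha$ that we use are bounded by $1$. No constant below then depends on $u_0$. We choose $\mu$ large first, and $\rho_0$ small afterwards.

Each modification of $u$ will be supported in $U$, with $j$-th derivative bounded by $C(\mu)\rho^{2-j}$ for $j\le2$. Its extension by zero is therefore $C^{1,1}$, and the bounds involving $C_*$ will follow.

\step1 We smooth $u$ so that \eqref{hyp} holds.

For small $\theta$ put $r=\theta\rho$. Cover $U$ by balls of radius $r(y_a)$ about points $y_a$, with bounded overlap. Take a subordinate partition of unity with $|\na^j\varphi_a|\lesssim r^{-j}$. Let $T_a$ be the quadratic Taylor polynomial of $u$ in normal coordinates at $y_a$, and let $\tilde u=\sum\varphi_aT_a$.

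On a fixed multiple of the $a$-th ball, $|D^j(T_a-u)|\lesssim r^{2-j}$ for $j\le2$. The products $\langle\partial_{il}u,\partial_ju\rangle$ are Christoffel symbols of $g-h$, so they have bounded Lipschitz constants. If $e$ is a unit vector tangent to $u$ at some point of the ball, it follows that $\langle D^2u,e\rangle$ oscillates there by $\lesssim r$. Hence
\[
|D^j\langle T_a-u,e\rangle|\lesssim r^{3-j}\qquad(j\le2).
\]
Both estimates pass to $\tilde u-u$. They give $|\tilde u^\#\delta-u^\#\delta|\lesssim\theta^2\rho^2$. Fix $\theta$ so that the last condition in \eqref{hyp} holds for $\tilde u$.

All derivatives of the $T_a$ are bounded. So the differences $T_a-T_{a'}$ on overlapping balls satisfy the two estimates for every $j$. Thus $\na^2\tilde u=\cO_1(1)$ and $\langle D^3\tilde u,e\rangle=\cO_1(1)$. Split $\tilde u$ on the $a$-th ball into its components tangent and normal to $u$ at $y_a$. The normal component has differential $\cO_1(\rho)$. We conclude that $\na^2(\tilde u^\#\delta)=\cO_1(1)$, and by interpolation $g-\tilde u^\#\delta=\cO_1(\rho^2)$. So \eqref{hyp} holds for $\tilde u$, which we rename $u$.

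\step2 We apply the Key Lemma.

By Lemma~\ref{lem:key}, there are $v=\tO(\rho^2)$ and a vector field $w=\tO(\rho^3)$ with
\[
h=\Q(v)+2\sym\na w^\flat+\cO_\lambda(\e r^2)+\tO(\rho^3),
\]
where from now on $r=\rho/\lambda$ and $\e=\mu^{-100p}$. Put $u_1=u+\sum v_\alpha\nu_\alpha+du(w)$. Using \eqref{hyp}, direct expansion gives
\[
u_1^\#\delta=u^\#\delta+\Q(v)+2\sym\na w^\flat+\tO(\rho^3),\qquad\na^2u_1=\na^2u+\sum_\alpha\na^2v_\alpha\,\nu_\alpha+\tO(\rho).
\]
The normal fields change by $\tO(\rho)$. If $\rho_0$ is small in terms of $\mu$, then $u_1$ and its defect $h_1$ satisfy
\begin{equation}\label{u1}
|\na^ju_1|\lesssim\mu^3r^{2-j}\quad(2\le j\le4),\qquad|\na^jh_1|\lesssim\e r^{2-j}\quad(j\le3).
\end{equation}
The components of its second fundamental form satisfy
\begin{equation}\label{reg}
|B_\alpha-\gamma\mu b_\alpha\xi_\alpha^2|\lesssim\mu^{1/2}\qquad(\alpha\le k).
\end{equation}
Note that $\mu^3r\le1$.

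\step3 We make the map isometric on most of $U$.

Subdividing a smooth triangulation, write $M$ as a finite union of smooth coordinate cubes. By dyadic subdivision, tile $U$ by cubes of side $\ell_0\approx\e^{1/3}r$. These form generation $0$. Put
\[
e_i=2^{-i}\mu^3\e^{1/3},\qquad\tau_i=(\mu^3e_i)^{1/4}.
\]
Then $\tau_0\le\mu^{-4p-1}$. If $Q$ has generation $i$ and side $\ell_i$, let $Q^\circ$ be the concentric cube of side $(1-\tau_i)\ell_i$. Call $Q\setminus Q^\circ$ the \emph{gap} of $Q$. The $2^n$ congruent subcubes of $Q^\circ$ are the \emph{children} of $Q$. Thus $\ell_i\approx2^{-i}\ell_0$ and $e_i\approx\mu^3\ell_i/r$.

We attach to each $Q$ a cubic polynomial $T_Q$. Let $u_Q$ be the sum of $u_1$, $T_Q$ and the polynomials of all ancestors of $Q$. We shall arrange that its defect $h_Q$ satisfies
\begin{equation}\label{hQ}
|D^jh_Q|\lesssim e_i\ell_i^{2-j}\quad\text{on }Q\qquad(j\le3).
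\end{equation}
Let $\hat u$ and $\hat h$ be the map and the defect of the parent of $Q$. In generation $0$ take $u_1$ and $h_1$. Then $\hat h$ satisfies the bounds in \eqref{hQ}, by induction or by \eqref{u1}. We choose $T_Q=Z_1+T^\perp+Z_2$ so that
\begin{equation}\label{jet}
\hat h-2\sym(D\hat u^\top DT_Q)\ \text{ has zero $2$-jet at the centre $y$ of }Q .
\end{equation}
The polynomials $Z_1,Z_2$ take values in the tangent space of $\hat u$ at $y$, and $T^\perp$ in the normal space. All three vanish at $y$.

First, $Z_1$ has degree two and removes the $1$-jet of $\hat h$. It satisfies $|D^jZ_1|\lesssim e_i\ell_i^{3-j}$, and leaves a homogeneous quadratic jet $H$ with coefficients $\lesssim e_i$. Next, $T^\perp$ is homogeneous quadratic, with
\[
2\sum_aD^2\hat u^a(y)\wedge D^2(T^\perp)^a=\mathcal R(H),\qquad|D^2T^\perp|\lesssim e_i .
\]
This is possible because $\hat u$ still satisfies \eqref{reg}, by \eqref{sum} below. By \eqref{gaussid}, the remaining jet is homogeneous quadratic and annihilated by $\mathcal R$. Its coefficients are $\lesssim\mu^3e_i$. Saint-Venant's theorem gives a homogeneous cubic $Z_2$ that removes it, with $|D^3Z_2|\lesssim\mu^3e_i$.

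On $Q$ we therefore have
\begin{equation}\label{TQ}
|D^jT_Q|\lesssim e_i\ell_i^{2-j},\qquad|D^j(Z_1+Z_2)|\lesssim\mu^3e_i\ell_i^{3-j}.
\end{equation}
Summing over the ancestors, for large $\mu$,
\begin{equation}\label{sum}
|D(u_Q-u_1)|\le r,\qquad|D^2(u_Q-u_1)|+|D^3(u_Q-u_1)|\le\tau_0,\qquad D^4(u_Q-u_1)=0 .
\end{equation}
Together with \eqref{u1}, this gives $|D^3h_Q|\lesssim\mu^3/r\approx e_i/\ell_i$, with a constant independent of the inductive hypothesis. By \eqref{jet}, the $2$-jet of $h_Q$ at $y$ is that of $-DT_Q^\top DT_Q$. So $|D^jh_Q(y)|\le e_i\ell_i^{2-j}$ for $j\le2$ and large $\mu$. Taylor's formula gives \eqref{hQ}, and the induction closes.

Let $t_i=\tau_i\ell_i$. Choose $\varphi_Q$ supported inside $Q$, equal to $1$ on $Q^\circ$, with $|D^j\varphi_Q|\lesssim t_i^{-j}$. Put
\[
u_2=u_1+\sum_Q\varphi_QT_Q .
\]
Let $F$ be the set of points of $U$ that lie in no gap. By \eqref{TQ} and \eqref{sum}, the partial sums have $|D^2(u_2-u_1)|\lesssim\tau_0$. So the series converges in $C^1$ to a $C^{1,1}$ map, which is smooth on $U'=U\setminus F$. By \eqref{hQ}, its defect $h_2$ vanishes on $F$. Also
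\begin{equation}\label{vol}
\vol U'\lesssim\sum_i\tau_i\vol U\lesssim\mu^{-4p-1}\vol U .
\end{equation}

Let $\rho'$ be the distance to $M\setminus U'$. On a gap of generation $i$ we have $\rho'\approx t_i$. For the upper bound, move into $Q^\circ$, then into the shrunken cube of a child, and so on; the lengths of these moves are summable. For the lower bound, note that $F$ stays at distance $\gtrsim t_i$ from the boundaries of the nearby cubes of generations at most $i+1$.

On the gap of $Q$ we have $u_2=\hat u+\varphi_QT_Q$. Since $T^\perp$ is normal at $y$, \eqref{TQ} gives, for $j\le2$,
\[
|D^j(D\hat u^\top T_Q)|\lesssim\mu^3e_i\ell_i^{3-j},\qquad|D^j(D\hat u^\top DT_Q)|\lesssim\mu^3e_i\ell_i^{2-j}.
\]
Hence $|D^jh_2|\lesssim\mu^3e_i\tau_i^{-3}t_i^{2-j}=\tau_it_i^{2-j}$ there. Altogether, on $U'$,
\begin{equation}\label{u2}
|\na^jh_2|\lesssim\tau_0\,\rho'^{\,2-j}\quad(j\le2),\qquad|\na^ju_2|\lesssim\mu^3\rho'^{\,2-j}\quad(2\le j\le4),
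\end{equation}
and $u_2$ satisfies \eqref{reg}.

\step4 We restore the positivity of the defect.

Let $\hat\rho'$ be the smooth version of $\rho'$ from \S\ref{sec:scale}. With the normal fields $\nu_\alpha$ of $u_2$, put
\[
\nu=\sum_{\alpha\le k}b_\alpha\nu_\alpha,\qquad u'=u_2+\frac{\hat\rho'^2}{2\gamma\mu}\,\nu\quad\text{on }U',
\]
and $u'=u_2$ elsewhere. We have $|\na^j\nu|\lesssim\rho'^{-j}$ for $j\le3$. The defect of $u'$ is exactly
\[
h'=h_2+\frac{\hat\rho'^2}{\gamma\mu}\langle\na^2u_2,\nu\rangle-\frac{(\hat\rho'^2\nu)^\#\delta}{4\gamma^2\mu^2}.
\]
By \eqref{reg} and \eqref{u2},
\[
\Big|h'-\hat\rho'^2\sum_{\alpha\le k}b_\alpha^2\xi_\alpha^2\Big|\lesssim\mu^{-1/2}\rho'^2,\qquad|\na^2u'|+|\na^2h'|\lesssim\mu^3\quad\text{on }U' .
\]
For large $\mu$, \eqref{K} now gives $K^{-1}\rho'^2g\le h'\le K\rho'^2g$, and $(u',\rho',\mu^4)$ is admissible. Clearly $\rho'\le\rho/2$. The volume bound follows from \eqref{vol}. Undoing the rescaling completes the proof.
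\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $\mu$ and $C_*$ as in Proposition~\ref{prop:iter}. Take $\rho_0$ so small that the proposition applies, that $2C_*\rho_0\le\frac1{10}$, and that the given map is strictly short for $(1-\rho_0^2)g$. Since $N\ge2n+1$, Nash's theorem \cite{n1} approximates this map uniformly by $C^1$ embeddings isometric for $(1-\rho_0^2)g$. Smoothing one of them gives a smooth embedding $u_0$ with
\[
\tfrac12\rho_0^2\,g\le g-u_0^\#\delta\le2\rho_0^2\,g .
\]
For all large $L_0$, the triple $(u_0,\rho_0,L_0)$ is admissible.

Iterating the proposition gives admissible triples $(u_j,\rho_j,\mu^{4j}L_0)$ with $\rho_j\le2^{-j}\rho_0$. The maps stay within $\frac1{10}$ of $u_0$ in the differential. They converge in $C^1$ to an isometric immersion $u$. Put $U_j=\{\rho_j>0\}$. Since $u_{j+1}=u_j$ outside $U_j$,
\[
\sup_j\int_M|\na^2u_j|^p\le\int_M|\na^2u_0|^p+\sum_{j\ge0}\big(\mu^{4j+4}L_0\big)^p\vol U_j<\infty ,
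\]
because $\vol U_j\le2^{-j}\mu^{-4pj}\vol M$. Hence $u\in W^{2,p}$.

As $|du-du_0|\le\frac1{10}$, the map $u$ is injective on balls of a radius depending only on $u_0$. Moreover $|u-u_0|\le2C_*\rho_0^2/L_0$. For large $L_0$, the map $u$ is therefore an embedding, as close to $u_0$ as we wish.
\end{proof}

\section{Weak solutions of the Gauss--Codazzi--Ricci equations}\label{sec:weak}

It remains to prove the lower bound. Let $\kappa_-(n)$ be the least $k\geq0$ with
\[
\binom{s_n-k+1}{2}\le\binom{n+3}{4}.
\]
Then $\kappa_-(n)=\big(\frac12-\frac1{\sqrt{12}}\big)n^2+O(n)=\frac{3-\sqrt3}6n^2+O(n)$.

\begin{proposition}\label{prop:lower}
Let $k<\kappa_-(n)$. For a Baire generic smooth metric on $M^n$, there is no nonempty open set on which the Gauss equation in codimension $k$ can be solved almost everywhere. In particular no such set has a $W^{2,2}$-isometric immersion into $\R^{n+k}$.
\end{proposition}

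\begin{proof}
The tensor $\sum_{\alpha\le k}B_\alpha\wedge B_\alpha$ depends only on $\sum B_\alpha\cdot B_\alpha\in S^2(S^2E)$. This is a symmetric $s_n\times s_n$ matrix of rank at most $k$. Such matrices form a variety of dimension $\binom{s_n+1}2-\binom{s_n-k+1}2$, which is less than $\dim\K$ by \eqref{dimK}. The attainable curvature tensors thus form a semialgebraic set whose closure $Z$ has empty interior.

At a given point, the metrics with curvature outside $Z$ form an open dense set. Using a countable dense set of points, we see that a generic metric has curvature outside $Z$ on a dense open subset of $M$. This proves the first assertion. For a $W^{2,2}$-isometric immersion, the tangential part of $D^2u$ is given by the Christoffel symbols. So \eqref{gaussid} is the Gauss equation, valid almost everywhere.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:crude}]
A constant map is strictly short. By Theorem~\ref{thm:main} and Proposition~\ref{prop:lower},
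\[
n+\kappa_-(n)\le N_p(n)\le\kappa(n)+C_0n\log p+1 .
\]
Now apply Theorem~\ref{thm:gauss}.
\end{proof}

\begin{corollary}
Let $2\le p<\infty$ and $\epsilon>0$, and let $n$ be large in terms of $p$ and $\epsilon$. On every smooth closed $(M^n,g)$, the Gauss--Codazzi--Ricci equations have a weak solution $\mathfrak S\in L^p$ in each codimension at least $\big(\frac{3-\sqrt3}6+\epsilon\big)n^2$. For generic $g$ they have none, even locally, in codimension at most $\big(\frac{3-\sqrt3}6-\epsilon\big)n^2$.
\end{corollary}

\begin{proof}
Let $u$ be given by Theorem~\ref{thm:main}. Its normal bundle is uniformly close to a smooth bundle. Projecting local frames of that bundle, we obtain adapted orthonormal frames $\mathsf P\in C^0\cap W^{1,p}$ along $u$. The connection form $\Omega=-d\mathsf P\,\mathsf P^{-1}$ lies in $L^p$. By approximation in $W^{1,2}$ it satisfies $d\Omega+\Omega\wedge\Omega=0$ in distributions, which is the Gauss--Codazzi--Ricci system. The second assertion is Proposition~\ref{prop:lower}.
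\end{proof}

\begin{remark}
The results are asymptotic. We have not optimised $C_0$, and Theorem~\ref{thm:main} gives no improvement on the smooth theory in low dimensions. The method also does not reach $p=\infty$, since each use of Proposition~\ref{prop:iter} enlarges the second derivatives on a small set. We leave open whether every smooth metric has $C^{1,1}$- or $C^2$-isometric immersions below the Janet dimension when $n$ is large.
\end{remark}

\end{document}
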